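\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}

\title[Riemann's relations and K\"ahler subgroups]{Riemann's bilinear relations and K\"ahler subgroups of direct products of surface groups}
\author{Claude}
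\date{Autonomous unpublished manuscript}
\keywords{K\"ahler groups, Subdirect products, Riemann surfaces, Abelian varieties}
\subjclass[2020]{32J27 (14F35, 20F65, 30F30)}

\begin{document}

\begin{abstract}
Delzant and Gromov asked which subgroups of a direct product of surface groups are K\"ahler, and which come from subvarieties of a product of Riemann surfaces. We answer both questions up to finite index, for any number $r$ of factors, in an explicit stable range. In particular:
\begin{itemize}
\item a full subdirect product of type $\FF_s$, $s\geq 2$, and of corank less than $2s$ is virtually K\"ahler if and only if the cup products of its factors satisfy Riemann's bilinear relations;
\item we determine the subgroups which come from non-degenerate subvarieties of dimension greater than $r/2$, together with the dimensions that occur.
\end{itemize}
Both bounds are optimal. The main step is to show that, after passing to a finite cover, Riemann's relations are the only obstruction to inducing a homomorphism from a surface group to a lattice by a holomorphic map to an abelian variety.
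\end{abstract}

\maketitle

\section{Introduction}

The fundamental groups of compact K\"ahler manifolds are known as \emph{K\"ahler groups}.

\vspace{.2cm}
\noindent{\bf Convention.} We fix $r\geq 2$ and closed orientable surfaces $S_1,\dots,S_r$ of genus at least two. We write $\G_i=\pi_1(S_i)$, $P=S_1\times\dots\times S_r$ and $D=\G_1\times\dots\times\G_r$. For $I\subset\{1,\dots,r\}$, the projections of $D$ and $P$ to the factors indexed by $I$ are $p_I$ and $q_I$. A \emph{product cover} of $P$ is a product of connected finite unramified covers of the $S_i$; we use the same word for its fundamental group. A complex structure on $P$ always means one on each factor, inducing either orientation.
\vspace{.2cm}

The fibrations of a compact K\"ahler manifold over hyperbolic orbisurfaces define a homomorphism from its fundamental group to a direct product of orbisurface groups. Many actions of K\"ahler groups on trees and cube complexes factor through it \cite{DG05,DP19}. This is the reason for the interest in the following two problems.

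\begin{question}[Delzant--Gromov \cite{DG05}]\label{q1}
Determine the subgroups of $D$ which are K\"ahler groups.
\end{question}

\begin{question}[Delzant--Gromov \cite{DG05}]\label{q2}
Determine the pairs $(G,n)$ for which $G\leq D$ is the image of the fundamental group of an $n$-dimensional subvariety of $P$.
\end{question}

Dimca, Papadima and Suciu \cite{DPS09} found the first K\"ahler subgroups which are not virtually direct products. Further examples are due to Biswas, Mj and Pancholi \cite{BMP14} and to Llosa Isenrich \cite{LI19,LI20}. These constructions all start from branched covers of elliptic curves. In the other direction, Llosa Isenrich \cite{LI20} showed that a K\"ahler full subdirect product of type $\FF_s$ with $s>r/2$ is virtually the kernel of a homomorphism induced by a holomorphic map to a complex torus. In \cite{LI24} he gave complete answers for three factors, for kernels of homomorphisms to $\ZZ^3$, and for smooth hypersurfaces. In these cases the torus has dimension at most one. The general problem is recalled as open in \cite{HLPSV}.

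These results describe the groups by the existence of certain holomorphic maps. We give a criterion which can be checked on the group, and which applies to any number of factors and to tori of any dimension.

A subgroup $G\leq D$ is \emph{VSP} (it virtually surjects onto pairs) if $p_I(G)$ has finite index in $p_I(D)$ whenever $|I|=2$. Question \ref{q1} reduces to such subgroups; see Section \ref{secBack}. By a theorem of Bridson, Howie, Miller and Short \cite{BHMS13}, a VSP subgroup contains a term of the lower central series of some product cover $D_0$. The space
\[
R=R(G)=\{\alpha\in \Hom(D_0,\QQ)\mid \alpha(G\cap D_0)=0\}
\]
does not depend on the choice of $D_0$, and we call its dimension the \emph{corank} of $G$. For example, if $G$ is the kernel of an epimorphism $\psi:D\to\ZZ^k$, then $R=\psi^*\Hom(\ZZ^k,\QQ)$ and the corank is $k$.

An element $\alpha\in R$ is a tuple $(\alpha_1,\dots,\alpha_r)$ of classes in the first cohomology of the factors of the cover. Let $R_I$ be the subspace on which $\alpha_i=0$ for all $i\notin I$. Its dimension is the corank of $p_I(G)$. Once the surfaces are oriented, their cup products give alternating forms on $R$,
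\[
\omega_i(\alpha,\beta)=\int\alpha_i\wedge\beta_i\qquad(1\leq i\leq r).
\]

\begin{definition*}
Let $G\leq D$ be a VSP subgroup.
\begin{itemize}
\item $G$ satisfies the \emph{Riemann relations} if there are orientations of the $S_i$ and a linear complex structure $J$ on $R_\RR=R\otimes\RR$ such that, for all $i$,
\[
\omega_i(J\alpha,J\beta)=\omega_i(\alpha,\beta),\qquad\text{and}\qquad \omega_i(\alpha,J\alpha)>0\ \text{ whenever }\alpha_i\neq0.
\]
\item $G$ is \emph{stable} if $\dim R_I\leq 2|I|-4$ for all $I$ with $|I|\geq2$.
\item $G$ is a \emph{K\"ahler image} if $G=f_*(\pi_1(X))$, where $X$ is a compact K\"ahler manifold, $f:X\to P$ is holomorphic for some complex structure on $P$, and $q_I\circ f$ is surjective whenever $|I|=2$. It is \emph{virtually a K\"ahler image} if a finite index subgroup is a K\"ahler image in a product cover.
\end{itemize}
\end{definition*}

The images classified in \cite[Theorem 1.1]{LI24} are K\"ahler images in this sense, by Proposition \ref{propLI} below. Our main result is the following.

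\begin{theorem}\label{thmMain}
For a stable VSP subgroup $G\leq D$ the following are equivalent:
\begin{enumerate}
\item $G$ is virtually K\"ahler;
\item $G$ is virtually a K\"ahler image;
\item $G$ satisfies the Riemann relations;
\item there are a product cover $P'$ with a complex structure, an abelian variety $B$, and a surjective holomorphic map $h:P'\to B$ with connected smooth generic fibre $H$, such that $\pi_1(H)$ maps isomorphically onto $\ker(h_*)$ and $\ker(h_*)$ is commensurable with $G$.
\end{enumerate}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ hold for every VSP subgroup.
\end{theorem}

Condition (3) is a finite system of polynomial equations and inequalities in the entries of $J$, so it can be decided algorithmically from the forms $\omega_i$. Note that $G$ is not assumed to be virtually coabelian; this is part of (4). For kernels we also obtain a version without passage to finite index (Corollary \ref{corExact}). In the following cases stability is automatic or forced, so that the answer is unconditional.

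\begin{corollary}\label{corMain}
Let $G\leq D$ be a VSP subgroup.
\begin{enumerate}
\item If $G$ is of type $\FF_s$, $s\geq2$, and has corank less than $2s$, then $G$ is virtually K\"ahler if and only if it satisfies the Riemann relations.
\item The same holds if each of the spaces $W_i=\{\alpha_i\mid\alpha\in R\}$ has dimension at most two.
\item If $G$ has corank at most five, then $G$ is virtually K\"ahler if and only if it satisfies the Riemann relations and $\dim R_I\leq2$ whenever $|I|=3$.
\end{enumerate}
\end{corollary}

The coranks treated in \cite{LI24} are those of (1) for $s=2$. The earlier constructions from elliptic curves fall under (2).

In Question \ref{q2} the complex structure on $P$ is given. For an irreducible subvariety $V\subset P$, let $G_V\leq D$ be the image of the fundamental group of its normalisation. Call $V$ \emph{large} if $\dim q_I(V)>|I|/2$ for every non-empty $I$. This holds, for instance, if $\dim V>r/2$ and $V$ is non-degenerate, meaning that it surjects onto every product of $\dim V$ factors.

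\begin{theorem}\label{thmSub}
Fix a complex structure on $P$, a subgroup $G\leq D$ and an integer $n$. Then $G$ is commensurable with a conjugate of $G_V$, for some large $n$-dimensional subvariety $V\subset P$, if and only if
\begin{enumerate}
\item $G$ is VSP and $R$ is a Hodge substructure of $H^1(D_0;\QQ)$;
\item $\dim R_I<|I|$ for every non-empty $I$; and
\item $\frac r2<n\leq r-\frac12\dim R$.
\end{enumerate}
In this case $G$ is stable and satisfies condition $(4)$ of Theorem \ref{thmMain}, for the given complex structure and with $\dim B=\frac12\dim R\leq r-n$.
\end{theorem}

For $n=r-1$ we recover the elliptic curve of \cite{LI24}. The theorem also determines the images for non-degenerate subvarieties of every codimension less than $r/2$, a range singled out in \cite[Section 5]{LI24}. It fails in dimension $r/2$ (Example \ref{exCan}).

The stable range is optimal too. For $r\geq3$ and $m\geq1$, let $\mathcal K(r,m)$ be the class of kernels of homomorphisms $D\to\ZZ^{2m}$ which are surjective on every factor and satisfy the Riemann relations, the genera being arbitrary. These groups are of type $\FF_{r-1}$ \cite{Koc10,Kuc14}.

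\begin{theorem}\label{thmSharp}
The class $\mathcal K(r,m)$ is non-empty, and the following hold.
\begin{enumerate}
\item If $m\leq r-2$, then all of its members are virtually K\"ahler.
\item If $r-1\leq m\leq\binom{r-1}{2}$, then some members are K\"ahler images, and some are not virtually K\"ahler images.
\item If $m>\binom{r-1}{2}$, then no member is virtually a K\"ahler image.
\end{enumerate}
\end{theorem}

Thus the Riemann relations cease to be sufficient exactly when stability fails in this class. We do not classify the unstable groups. In particular we do not decide whether the K\"ahler images in (2) are themselves K\"ahler.

\subsection*{Structure}
Section \ref{secBack} contains background and the necessary conditions. In Section \ref{secHaupt} we construct complex structures from the Riemann relations, and in Section \ref{secFibre} we compute the fundamental groups of fibres of maps to abelian varieties. These two results give Theorem \ref{thmMain} and Corollary \ref{corMain} in Section \ref{secStable}. Theorem \ref{thmSub} is proved in Section \ref{secSub}, and Theorem \ref{thmSharp} in Section \ref{secUnstable}.

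\section{Background}\label{secBack}

A subgroup $G\leq D$ is \emph{subdirect} if it surjects onto every factor, and \emph{full} if it meets every factor non-trivially. It is of type $\FF_s$ if it has a classifying space with finite $s$-skeleton. We write $\gamma_c$ for the $c$-th term of the lower central series.

\begin{theorem}[{\cite{BHMS13} for (1) and (2), \cite{Koc10} for (3)}]\label{thmBHMS}
Let $G\leq D$.
\begin{enumerate}
\item A finitely presented full subdirect product is VSP, and a VSP subgroup is finitely presented.
\item If $G$ is VSP, then $\gamma_c(D_0)\leq G$ for some product cover $D_0$ and some $c\geq2$.
\item If $G$ is a full subdirect product of type $\FF_s$ with $s\geq2$, then $p_I(G)$ has finite index in $p_I(D)$ whenever $|I|\leq s$.
\end{enumerate}
\end{theorem}

We call a product cover as in (2) \emph{adapted} to $G$. By (2), a VSP subgroup is a full subdirect product of the surface groups $p_i(G)$.

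A K\"ahler subgroup of a product of surface groups embeds as a subdirect product of a free abelian group and some surface groups \cite[Section 2]{LI24}. After superfluous factors are discarded, it is therefore virtually $\ZZ^k\times G$, where $G$ is trivial, a surface group, or a VSP subgroup. The factor $\ZZ^k$ is dealt with in Remark \ref{remCentre}.

\begin{lemma}\label{lemInv}
The space $R(G)$, its subspaces $R_I$ and, up to positive multiples, the forms $\omega_i$ are independent of the adapted cover. They depend only on the commensurability class of the VSP subgroup $G\leq D$.
\end{lemma}

\begin{proof}
Let $D_0$ be adapted and let $D_1\leq D_0$ be a product cover. Then $D_1$ is adapted, and restriction from $D_0$ to $D_1$ is injective on rational characters. A character of $D_1$ which vanishes on $G\cap D_1$ factors through a finite index subgroup of the finitely generated nilpotent group $D_0/\gamma_c(D_0)$. Hence it extends to $D_0$. The extension vanishes on $G\cap D_0$, because a rational character which vanishes on a finite index subgroup is zero. So restriction identifies the two versions of $R$. It multiplies $\omega_i$ by the degree of the $i$-th cover. Finally, two commensurable subgroups have a common adapted cover, on which they define the same space.
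\end{proof}

The next result rests on the theorem of Siu and Beauville.

\begin{proposition}[{\cite[Proposition 9.5]{LI20}}]\label{propLI}
Let $X$ be a compact K\"ahler manifold. Let $\phi:\pi_1(X)\to D$ have finitely presented full subdirect image, and assume that every $p_i\circ\phi$ has finitely generated kernel. Then, for some complex structure on $P$, the homomorphism $\phi$ is induced by a holomorphic map $f:X\to P$, and $q_I\circ f$ is surjective whenever $|I|=2$.
\end{proposition}

\begin{lemma}\label{lemImage}
Let $G$ be a VSP subgroup which is the quotient of a K\"ahler group by a finitely generated normal subgroup. Then $G$ is a K\"ahler image in the product cover $p_1(G)\times\dots\times p_r(G)$.
\end{lemma}

\begin{proof}
By Proposition \ref{propLI} it is enough to show that $L=G\cap\ker(p_i)$ is finitely generated. Choose an adapted cover $D_0$ which is normal in $D$, and write $\gamma_c(D_0)=N_1\times\dots\times N_r$. For $j\neq i$ the group $p_j(L)$ has finite index in $\G_j$. The quotient $p_j(L)/N_j$ is finitely generated and virtually nilpotent, hence finitely presented. So $N_j$ is the normal closure in $p_j(L)$ of a finite set. These finite sets, together with finitely many elements of $L$ whose images generate every $p_j(L)$, generate a subgroup of $L$ containing $\prod_{j\neq i}N_j$. The quotient $L/\prod_{j\neq i}N_j$ lies in a finitely generated virtually nilpotent group, so it is finitely generated.
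\end{proof}

Let $X$ be a compact K\"ahler manifold and let $f=(f_1,\dots,f_r):X\to P$ be a holomorphic map with $q_I\circ f$ surjective whenever $|I|=2$. A surjective holomorphic map of compact connected manifolds induces a homomorphism of fundamental groups with image of finite index, so $G=f_*(\pi_1(X))$ is VSP. We may replace $P$ by an adapted cover and $X$ by the corresponding connected cover. By Lemma \ref{lemInv} this changes neither $R$ nor the numbers $\dim q_I(f(X))$. We then say that $f$ is \emph{adapted}.

The following observation is essentially contained in \cite[Section 6]{LI20}.

\begin{lemma}\label{lemNec}
If $f$ is adapted, then $R$ is a Hodge substructure of $H^1(P;\QQ)$ and $G$ satisfies the Riemann relations.
\end{lemma}

\begin{proof}
The space $R$ is the kernel of the morphism of Hodge structures $f^*:H^1(P;\QQ)\to H^1(X;\QQ)$. Hence $R_\RR$ is preserved by the operator $J$ which acts on each $H^1(S_i;\RR)$ as the Hodge star $*$. This operator preserves the cup product of $S_i$, and $\int\alpha_i\wedge*\alpha_i>0$ for $\alpha_i\neq0$.
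\end{proof}

In this situation $R_I^{1,0}$ has complex dimension $\frac12\dim R_I$. It consists of the tuples $(\eta_i)_{i\in I}$ of holomorphic one-forms with $\sum f_i^*\eta_i=0$. In the language of web geometry, these are abelian relations between the foliations defined by the $f_i$. They can be counted by the classical method of Bol and Chern; see \cite{PP15}. Take a general point $x\in X$ and local coordinates $z_i$ centred at $f_i(x)$, and put $\ell_i=d_x(z_i\circ f_i)\in T_x^*X$. The $\ell_i$ with $i\in I$ span a space of dimension $\dim q_I(f(X))$.

\begin{lemma}\label{lemJets}
If $f$ is adapted and $I$ is non-empty, then
\[
\tfrac12\dim R_I\leq\sum_{k\geq1}\dim\Big\{(c_i)\in\CC^I\ \Big|\ \sum_{i\in I}c_i\ell_i^k=0\Big\}.
\]
In particular, $\dim R_I\leq(|I|-1)(|I|-2)$.
\end{lemma}

\begin{proof}
For $\eta\in R_I^{1,0}$, let $F_i(z_i)$ be the local primitive of $\eta_i$ with $F_i(0)=0$. Then $\sum F_i\circ f_i=0$ near $x$. Filter $R_I^{1,0}$ by the subspaces on which all $F_i$ vanish to order at least $k$. On the $k$-th subspace, the coefficients $c_i$ of $z_i^k$ satisfy $\sum c_i\ell_i^k=0$, and they all vanish precisely on the next subspace. This proves the first inequality.

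The $\ell_i$ are pairwise non-proportional, so any $k+1$ of their $k$-th powers are linearly independent. The $k$-th summand is thus at most $\max(0,|I|-k-1)$, and the sum is at most $\binom{|I|-1}{2}$.
\end{proof}

\section{From Riemann relations to holomorphic maps}\label{secHaupt}

Haupt \cite{Hau20} determined which classes in $H^1(S;\CC)$ are represented by a holomorphic form for some complex structure on a surface $S$. Kapovich \cite{Kap20} reproved this using the action of the symplectic group, and D\'eev \cite{Dee20} studied the problem for several classes. For a rational subspace of $H^1(S)$ the problem contains the Schottky problem, as the case of the whole space shows. The main result of this section is that the difficulty disappears in a finite cover.

\begin{theorem}\label{thmHaupt}
Let $S$ be a closed oriented surface of genus $g\geq2$. Let $W\leq H^1(S;\QQ)$ be a subspace and let $\omega$ be the cup product on $W$. Let $J$ be a complex structure on $W_\RR$ which preserves $\omega$ and satisfies $\omega(\alpha,J\alpha)>0$ for $\alpha\neq0$. Then there are a finite unramified cover $\pi:S'\to S$ and a complex structure on $S'$ such that $\pi^*(\alpha+\sqrt{-1}\,J\alpha)$ is the class of a holomorphic one-form for every $\alpha\in W_\RR$.
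\end{theorem}

We will use an integral form of Witt's theorem, and include its proof for completeness. A family of vectors in a lattice is \emph{primitive} if it is part of a basis.

\begin{lemma}\label{lemWitt}
Let $M$ be a unimodular symplectic lattice of rank $2g$ and let $k<g$. Any two primitive families $(v_1,\dots,v_k)$ and $(v_1',\dots,v_k')$ with the same Gram matrix lie in the same orbit of $\mathrm{Sp}(M)$.
\end{lemma}

\begin{proof}
By induction we may assume that $v_j=v_j'$ for $j<k$. Let $L$ be the span of these vectors, and put $v=v_k$ and $v'=v_k'$. Then $v-v'\in L^\perp$. We must move $v$ to $v'$ while fixing $L$ pointwise.

Suppose first that $(v_1,\dots,v_{k-1},v,v')$ is primitive. By unimodularity there is $w\in L^\perp$ with $\langle v,w\rangle=1$ and $\langle v',w\rangle=1-\langle v',v\rangle$. Then $v''=v+w$ satisfies $\langle v,v''\rangle=\langle v',v''\rangle=1$. The transvections $y\mapsto y+\langle y,u\rangle u$ for $u=v''-v$ and for $u=v''-v'$ fix $L$. The first sends $v$ to $v''$, and the second sends $v'$ to $v''$.

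In general, let $L'$ be the saturation of $L+\ZZ v+\ZZ v'$. The lattice $M/L'$ has rank at least $2g-k-1>k-1$. The cokernel of $L^\perp\to M/L'$ is a quotient of $M/L^\perp\cong\ZZ^{k-1}$. By the elementary divisor theorem, some $z\in L^\perp$ has primitive image in $M/L'$. The first case now applies to both pairs $(v,v+z)$ and $(v',v+z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmHaupt}]
We may assume that $\dim W=2w>0$. Let $\Lambda$ be the image of $H_1(S;\ZZ)$ in $W^*$. Give the torus $A=W_\RR^*/\Lambda$ the complex structure for which the classes $\alpha+\sqrt{-1}\,J\alpha$ are holomorphic.

By a \emph{marked surface} we mean a closed oriented surface $\Sigma$ with an epimorphism $H_1(\Sigma;\ZZ)\to\Lambda$. Its \emph{class} is the alternating form on $W$ obtained by pulling back to $\Sigma$ and taking the cup product. Thus $S$ is a marked surface of class $\omega$. We will construct a cover of $S$ and a curve mapping to $A$ which have the same genus and the same class.

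Choose a basis $x_1,y_1,\dots,x_w,y_w$ of $W_\RR$ which is symplectic for $\omega$ and satisfies $y_j=Jx_j$. The class $\theta=\sum x_j\wedge y_j\in H^2(A;\RR)$ is a K\"ahler class. It is rational, being the inverse of $\omega$. Moreover $\int_A\theta^{w-1}\wedge\alpha\wedge\beta$ is a fixed positive multiple of $\omega(\alpha,\beta)$. Let $C\subset A$ be a smooth complete intersection curve, cut out by very ample divisors whose class is a multiple of $\theta$; if $w=1$, let $C=A$. By the Lefschetz hyperplane theorem $C$ is a marked surface. Its class is $\frac st\,\omega$ for some positive integers $s$ and $t$. Denote its genus by $g_C$.

Let $n\geq2$ be an integer, and let $S^{(n)}\to S$ be the regular cover with group $\Lambda/n\Lambda$. The image of $H_1(S^{(n)};\ZZ)$ in $\Lambda$ is $n\Lambda$, and we mark $S^{(n)}$ by dividing by $n$. The cover has degree $n^{2w}$, so the class of $S^{(n)}$ is $n^{2w-2}\omega$. Its genus exceeds $w$, so the marking identifies $H_1(S^{(n)};\ZZ)$ with $\Lambda\oplus\Lambda'$ for some $\Lambda'\neq0$. An epimorphism onto $\ZZ/2s$ which vanishes on $\Lambda$ defines a cover $S'\to S^{(n)}$ on which the marking is still surjective. The class of $S'$ is $2s\,n^{2w-2}\omega$, and its genus $g'$ satisfies
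\[
2g'-2=2s\,n^{2w}(2g-2).
\]

Now put $d=2t\,n^{2w-2}$ and
\[
b=2g'-2-d(2g_C-2)=2n^{2w-2}\big(s\,n^2(2g-2)-t(2g_C-2)\big).
\]
The number $b$ is even. Fix $n$ so large that $b\geq2d$ and $g'>2w$. Choose $b$ points in a disc in $C$. Let $C'\to C$ be the branched cover of degree $d$ which is trivial outside the disc and has the local monodromies
\[
(1\,2),(1\,2),(2\,3),(2\,3),\dots,(d-1\ d),(d-1\ d),
\]
followed by an even number of copies of $(1\,2)$. The Riemann surface $C'$ is connected. It is marked by the holomorphic map $C'\to A$, because the complement of the disc lifts to $C'$. Its class is $d\frac st\omega=2s\,n^{2w-2}\omega$, and its genus is $g'$ by the Riemann--Hurwitz formula.

The markings give primitive embeddings of $\Hom(\Lambda,\ZZ)$ into $H^1(S';\ZZ)$ and $H^1(C';\ZZ)$ which induce the same alternating form. By Lemma \ref{lemWitt}, they correspond under a symplectic isomorphism of these lattices. Every such isomorphism is induced by an orientation preserving diffeomorphism $S'\to C'$. Pull back the complex structure of $C'$ by this diffeomorphism. Then $\frac1n\pi^*(\alpha+\sqrt{-1}\,J\alpha)$ is the pull-back of a holomorphic form on $A$.
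\end{proof}

The division by $n$ is what makes the proof work. It multiplies the ratio of the Euler characteristic to the class by $n^2$, and so leaves room for the branch points.

\section{Fibres of maps to abelian varieties}\label{secFibre}

The following theorem was proved in \cite{DPS09} for maps with isolated critical points onto a curve. A version for tori filtered by elliptic curves is in \cite{LI20}. Shimada \cite{Shi03,Shi10} obtained closely related exact sequences for general fibrations, using the same hypothesis on the critical locus. We give a direct proof of the form that we need.

\begin{theorem}\label{thmFibre}
Let $B$ be an abelian variety of dimension $m\geq1$, and let $Y$ be a connected smooth projective variety of dimension at least $m+2$. Let $h:Y\to B$ be a holomorphic map which is surjective on fundamental groups and is a submersion outside a subvariety of codimension at least three. Then $h$ is surjective, the fibre $H$ over a regular value is connected, and the sequence
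\[
1\to\pi_1(H)\to\pi_1(Y)\to\pi_1(B)\to1
\]
is exact.
\end{theorem}

Call a map a \emph{$\Pi_1$-equivalence} if it induces an equivalence of fundamental groupoids.

\begin{lemma}\label{lemLocal}
Let $T$ be a $2$-connected manifold and let $\varphi:E\to T$ be a continuous surjection. Let $\mathcal U$ be a basis of $T$ consisting of contractible open sets. Assume that $\varphi^{-1}(U')\to\varphi^{-1}(U)$ is a $\Pi_1$-equivalence for all $U'\subset U$ in $\mathcal U$. Then $\varphi^{-1}(U)\to E$ is a $\Pi_1$-equivalence for every $U\in\mathcal U$.
\end{lemma}

\begin{proof}
Regard $\mathcal U$ as a poset. If every finite intersection of members of an open cover is a union of members, then the space is weakly equivalent to the homotopy colimit of the cover \cite[Proposition 4.6]{DI04}. So $E$ is weakly equivalent to $\hocolim_{\mathcal U}\varphi^{-1}(U)$, and $T$ to the classifying space $B\mathcal U$.

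Let $F(U)$ be the nerve of the fundamental groupoid of $\varphi^{-1}(U)$. The natural map from the singular complex of $\varphi^{-1}(U)$ to $F(U)$ is $2$-connected. Hence so is the induced map of homotopy colimits, and it suffices to show that $F(U)\to\hocolim F$ is a $\Pi_1$-equivalence. All maps in the diagram $F$ are homotopy equivalences. By Quillen's lemma \cite[\S1]{Qui73}, $F(U)$ is therefore the homotopy fibre of $\hocolim F\to B\mathcal U$. As $B\mathcal U$ is $2$-connected, the long exact sequence of homotopy groups gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFibre}]
The map $h$ is proper and is somewhere a submersion, so it is surjective. Let $\Sigma$ be its critical locus.

\emph{Step 1: reduction to $\dim Y=m+2$.} Embed $Y$ in a projective space, and let $L$ be a general linear subspace of codimension $e=\dim Y-m-2$. Then $L$ is transverse to $Y$ and to $H$. By the Lefschetz hyperplane theorem, the inclusions $Y\cap L\to Y$ and $H\cap L\to H$ are $\Pi_1$-equivalences.

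A critical point of $h|_{Y\cap L}$ either lies in $\Sigma\cap L$, which has dimension at most $m-1$, or is a point $y\notin\Sigma$ at which $L$ is not transverse to the fibre of $h$. For fixed $y\notin\Sigma$, the condition $y\in L$ has codimension $e$. The failure of transversality says that $e$ linear forms on an $(e+2)$-dimensional space are dependent, which is a further condition of codimension three. For general $L$, these points therefore form a set of dimension at most $\dim Y-e-3=m-1$. We may thus replace $Y$ by $Y\cap L$, and assume that $\dim Y=m+2$ and $\dim\Sigma\leq m-1$.

\emph{Step 2: the local statement.} Let $\Delta=h(\Sigma)$. There is a closed subvariety $Z\subset B$ of codimension at least two such that $\Delta\setminus Z$ is smooth of pure dimension $m-1$, or empty, and the reduced variety $\Sigma$ is finite and \'etale over $\Delta\setminus Z$. Call a contractible open set $U\subset B\setminus Z$ \emph{good} if $h^{-1}(b)\to h^{-1}(U)$ is a $\Pi_1$-equivalence for every regular value $b\in U$. We claim that the good sets form a basis of $B\setminus Z$.

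Balls which are disjoint from $\Delta$ are good by Ehresmann's theorem. Near a point of $\Delta\setminus Z$, choose coordinates $(u,t)\in\CC^{m-1}\times\CC$ with $\Delta=\{t=0\}$. Let $U=U_1\times U_2$ be a small polydisc in these coordinates. At a point of $\Sigma$ over $U$, the image of $dh$ contains the tangent space of $\Delta$. Hence
\[
u\circ h:h^{-1}(U_1\times\overline U_2)\to U_1
\]
is a submersion. It is proper, and it is also a submersion on the boundary, so it is a trivial fibre bundle. Its fibre $M_u$ is a complex threefold with boundary, on which $t\circ h$ is a proper holomorphic function with finitely many critical points. By \cite{Mil68}, $M_u$ is obtained up to homotopy from any regular fibre of this function by attaching $3$-cells. So $U$ is good, and the claim follows.

\emph{Step 3: the global statement.} Let $\widehat h:\widehat Y\to\CC^m$ be the pull-back of $h$ to the universal cover of $B$. Then $\widehat Y$ is connected and $\pi_1(\widehat Y)=\ker(h_*)$. Let $\widehat Z\subset\CC^m$ be the preimage of $Z$. Put $T=\CC^m\setminus\widehat Z$ and $E=\widehat h^{-1}(T)$.

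As $\widehat Z$ has real codimension at least four, $T$ is $2$-connected. The set $h^{-1}(Z)$ has complex codimension at least two, since $h$ is a submersion outside $\Sigma$. So $E\to\widehat Y$ is a $\Pi_1$-equivalence. Every good set contains a regular value, so the lifts of the good sets satisfy the hypothesis of Lemma \ref{lemLocal}. It follows that $H\to E$ is a $\Pi_1$-equivalence. Hence so is $H\to\widehat Y$, which is the assertion.
\end{proof}

\section{The stable case}\label{secStable}

Stability is precisely the condition that allows us to apply Theorem \ref{thmFibre}.

\begin{proposition}\label{propStable}
Let $G\leq D$ be a stable VSP subgroup to which $D$ is adapted. Suppose that $P$ has a complex structure for which $R$ is a Hodge substructure of $H^1(P;\QQ)$. Let $B$ be the quotient of $(R^{1,0})^*$ by the image of $H_1(P;\ZZ)$, and let $h:P\to B$ be the map given by integration.

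Then $h$ is surjective, its smooth generic fibre $H$ is connected, $\pi_1(H)$ maps isomorphically onto $K=\ker(h_*)$, and $G$ has finite index in $K$.
\end{proposition}

\begin{proof}
The torus $B$ is a quotient of the Albanese variety of $P$, so it is an abelian variety. It has dimension $m=\frac12\dim R\leq r-2$. The homomorphism $h_*$ is surjective, and $K$ is the common kernel of the elements of $R$. In particular $G\leq K$.

A point $x\in P$ is critical for $h$ if and only if some non-zero $\eta=(\eta_i)\in R^{1,0}$ vanishes at $x$. Consider the $\eta$ for which $\{i\mid\eta_i\neq0\}$ is a given set $I$. Up to scalars they form a variety of dimension at most $\frac12\dim R_I-1$, and each of them has a zero set of dimension $r-|I|$. If there is such an $\eta$, then $|I|\geq3$ because $G$ is VSP. By stability, these zero sets sweep out a set of dimension at most
\[
r-|I|+\tfrac12\dim R_I-1\leq r-3.
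\]
So Theorem \ref{thmFibre} applies, and $\pi_1(H)=K$. This is trivially true if $m=0$.

It remains to show that $G$ has finite index in $K$. Both groups contain $N=\gamma_c(D)$. The fundamental group of the set of regular values acts on $H^1(H;\QQ)=\Hom(K,\QQ)$ by monodromy, and this action is induced by conjugation in $D$. By Deligne's theorems \cite[4.2.6 and 4.1.1]{Del71}, the action is semisimple, and its invariants are the restrictions of the classes in $H^1(P;\QQ)$. The subspace $\Hom(K/N,\QQ)$ is invariant. The action on it is unipotent, because $D/N$ is nilpotent. So the action on it is trivial, and every $\beta\in\Hom(K/N,\QQ)$ extends to a character $\alpha$ of $D$.

If $\beta$ vanishes on $G$, then $\alpha\in R$, and hence $\beta=0$. Thus $G/N$ surjects onto the rational abelianisation of the finitely generated nilpotent group $K/N$. It therefore has finite index.
\end{proof}

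\begin{proof}[Proof of Theorem \ref{thmMain}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ follow from Lemmas \ref{lemInv}, \ref{lemImage} and \ref{lemNec}, without any use of stability. If (4) holds, then $G\cap\ker(h_*)$ is the fundamental group of a finite cover of $H$, which gives (1).

Assume (3). By Lemma \ref{lemInv} we may pass to a product cover and assume that $D$ is adapted. The symmetric form $\omega_i(\alpha,J\beta)$ is $J$-invariant and positive semi-definite, with kernel $\{\alpha\mid\alpha_i=0\}$. So $J$ induces a complex structure on $W_i\otimes\RR$, where $W_i=\{\alpha_i\mid\alpha\in R\}\leq H^1(S_i;\QQ)$. This complex structure satisfies the hypotheses of Theorem \ref{thmHaupt}.

Applying that theorem to every factor, we obtain a product cover $P'$ with a complex structure in which $\alpha+\sqrt{-1}\,J\alpha$ is holomorphic for all $\alpha\in R_\RR$. Hence $R$ is a Hodge substructure of $H^1(P';\QQ)$. The cover $P'$ is still adapted. Proposition \ref{propStable}, applied to $G\cap\pi_1(P')$, gives (4).
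\end{proof}

\begin{proof}[Proof of Corollary \ref{corMain}]
The Riemann relations are always necessary, and the condition on triples in (3) is necessary by Lemma \ref{lemJets}. Conversely, assume the stated conditions. The corank is then even, and it suffices to check that $G$ is stable. Recall that $R_I=0$ if $|I|\leq2$.

In (1), Theorem \ref{thmBHMS} gives $R_I=0$ for $|I|\leq s$. For $|I|>s$ we have $\dim R_I\leq2s-2\leq2|I|-4$. In (2), let $I'$ be obtained from $I$ by deleting two elements. Then $R_I$ embeds in $\bigoplus_{i\in I'}W_i$, which has dimension at most $2|I|-4$. In (3), we have $\dim R_I\leq4\leq 2|I|-4$ for $|I|\geq4$.
\end{proof}

For kernels no passage to finite index is needed if the condition is stated geometrically.

\begin{corollary}\label{corExact}
Let $\psi:D\to\ZZ^k$ be an epimorphism whose kernel $G$ is a stable subdirect VSP subgroup. Then $G$ is K\"ahler if and only if, for some complex structure on $P$, the homomorphism $\psi$ is induced by a holomorphic map to a complex torus.
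\end{corollary}

\begin{proof}
The group $D$ is adapted, and the second condition says that $R$ is a Hodge substructure. It is necessary by Lemmas \ref{lemImage} and \ref{lemNec}. It is sufficient by Proposition \ref{propStable}, since here $K=G$.
\end{proof}

\begin{example}
Let $C$ be a Riemann surface of genus $g\geq2$. The kernel of the sum map $\pi_1(C)^r\to H_1(C;\ZZ)$ is stable exactly when $r\geq g+2$. In this range it is a K\"ahler group of type $\FF_{r-1}$ and corank $2g$.
\end{example}

\begin{remark}\label{remCentre}
If $G$ is stable, then $\ZZ^k\times G$ is virtually K\"ahler if and only if $k$ is even and $G$ satisfies the Riemann relations. Indeed, suppose that $\ZZ^k\times G$ is virtually K\"ahler. Then $\ZZ^k\times G_1$ is K\"ahler for some finite index subgroup $G_1\leq G$. By Lemma \ref{lemImage} and Theorem \ref{thmMain}, the Riemann relations hold and some finite index subgroup $G_2\leq G_1$ is K\"ahler. Both $G_2$ and $\ZZ^k\times G_2$ have even first Betti number, so $k$ is even. The converse is clear.
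\end{remark}

\section{Subvarieties of small codimension}\label{secSub}

In this section we prove Theorem \ref{thmSub}. We need two classical facts of linear algebra.
\begin{itemize}
\item (Horn \cite{Hor55}.) A finite family of vectors can be partitioned into two linearly independent families if every subfamily with $k$ members has rank at least $k/2$.
\item (Rado \cite{Rad42}.) Let $(X_j)_{j\in K}$ be finitely many non-empty subsets of a finite-dimensional vector space. The maximal rank of a family of vectors $t_j\in X_j$ is the minimum over $K'\subset K$ of $|K\setminus K'|+\dim\operatorname{span}\bigcup_{j\in K'}X_j$.
\end{itemize}

The next statement can be seen as an analogue of Clifford's theorem. It says that a large subvariety satisfies no more relations than its codimension allows.

\begin{proposition}\label{propCliff}
If $V\subset P$ is large, then $G_V$ is VSP, and $\frac12\dim R_I(G_V)\leq|I|-\dim q_I(V)$ for every non-empty $I$.
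\end{proposition}

\begin{proof}
Let $X$ be a projective resolution of $V$, and let $f:X\to P$ be the induced map. Then $f_*(\pi_1(X))=G_V$, and $q_I\circ f$ is surjective for $|I|=2$. So $G_V$ is VSP, and we may assume that $f$ is adapted. The summand with $k=1$ in Lemma \ref{lemJets} equals $|I|-\dim q_I(V)$. We show that the other summands vanish.

Fix $i$. If $i\notin I'$, then the images in $T_x^*X/\CC\ell_i$ of the $\ell_j$ with $j\in I'$ have rank
\[
\dim q_{I'\cup\{i\}}(V)-1\geq|I'|/2.
\]
By Horn's theorem, the indices $j\neq i$ split into two sets $I_1$ and $I_2$ such that $(\ell_j)_{j\in I_a\cup\{i\}}$ is linearly independent for $a=1,2$. Choose $v_a\in T_xX$ with $\ell_i(v_a)=1$ and $\ell_j(v_a)=0$ for $j\in I_a$. For $k\geq2$, the symmetric $k$-linear form $\sum_jc_j\ell_j^k$ takes the value $c_i$ on $(v_1,v_2,\dots,v_2)$. As $i$ was arbitrary, the $\ell_j^k$ are linearly independent.
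\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSub}]
Conditions (1)--(3) are invariant under conjugation and commensurability. If $V$ is large of dimension $n$, then $G_V$ satisfies them by Lemma \ref{lemNec} and Proposition \ref{propCliff}.

Conversely, assume (1)--(3). For $|I|\geq3$ we have $\dim R_I\leq|I|-1\leq2|I|-4$, so $G$ is stable. Apply Proposition \ref{propStable} on an adapted cover $P_0$. We obtain a map $h:P_0\to B$ with $\dim B=m=\frac12\dim R$, whose smooth fibres have fundamental group commensurable with $G$. This proves the last assertion of the theorem.

Let $x\in P_0$ be a general point and let $H$ be the fibre through $x$. Let $t_j\in(R^{1,0})^*$ be the image under $dh$ of a non-zero vector tangent to the $j$-th factor at $x$. Then $T_xH$ is the space of linear relations between $t_1,\dots,t_r$. So the rank of $dq_I$ on $T_xH$ is
\[
|I|-m+\operatorname{rank}(t_j)_{j\notin I}.
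\]
As $x$ varies, the vectors $t_j$ with $j\notin I'$ span the annihilator of $R_{I'}^{1,0}$, which has dimension $m-\frac12\dim R_{I'}$. Since $x$ is general, Rado's theorem shows that the rank of $dq_I$ on $T_xH$ equals
\[
\min_{I'\supset I}\Big(|I'|-\tfrac12\dim R_{I'}\Big).
\]
By (2), this number exceeds $|I|/2$ for every non-empty $I$.

By (3) we have $2\leq n\leq\dim H$. Let $X\subset H$ be a general $n$-dimensional linear section through $x$ in a projective embedding. It is smooth and connected, and $\pi_1(X)=\pi_1(H)$. The rank of $dq_I$ on $T_xX$ is the smaller of $n$ and its rank on $T_xH$, so it exceeds $|I|/2$. Hence the image $V$ of $X$ in $P$ is large and has dimension $n$. The map from $X$ to the normalisation of $V$ is finite and surjective, so the image of $\pi_1(X)$ has finite index in $G_V$.
\end{proof}

\begin{example}\label{exCan}
Let $C$ be a non-hyperelliptic curve of genus $g\geq3$ and let $r=2g-2$. Let $V\subset C^r$ be the closure of the set of ordered reduced canonical divisors. It is irreducible by the uniform position theorem \cite[Chapter III]{ACGH}, and $\dim q_I(V)=\min(|I|,g-1)$. So $V$ satisfies the inequality defining largeness for all proper subsets $I$, and $\dim V=r/2$. By Abel's theorem $V$ lies in a fibre of the sum map to the Jacobian. Hence $\dim R\geq2g>r$, and both condition (2) and the upper bound in (3) of Theorem \ref{thmSub} fail.
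\end{example}

\section{Beyond the stable range}\label{secUnstable}

K\"ahler images are subject to a further constraint, which compares the forms $\omega_i$ with each other. We fix these forms by computing them on one adapted cover.

\begin{proposition}\label{propIneq}
Let $r\geq3$ and let $G$ be virtually a K\"ahler image. Then the Riemann relations hold for some orientations and some $J$ with the following property. There are $i\neq j$ such that the quadratic forms $Q_k(\alpha)=\omega_k(\alpha,J\alpha)$ satisfy
\[
Q_j\leq(r-2)\sum_{k\neq i,j}Q_k.
\]
\end{proposition}

\begin{proof}
Let $f:X\to S_1'\times\dots\times S_r'$ be an adapted map whose image on fundamental groups has finite index in $G$. Let $J$ be the Hodge star, as in Lemma \ref{lemNec}. For $\alpha\in R_\RR$, the holomorphic forms $\eta_k=\alpha_k+\sqrt{-1}*\alpha_k$ satisfy $\sum f_k^*\eta_k=0$. We have
\[
\frac{\sqrt{-1}}2\int_{S_k'}\eta_k\wedge\overline\eta_k=\lambda_kQ_k(\alpha),
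\]
where the constants $\lambda_k>0$ account for the change of cover.

Let $\kappa$ be a K\"ahler form on $X$ and let $n=\dim X$. Let $\sigma_k$ be the pull-back to $X$ of an area form of total mass one on $S_k'$. The numbers $d_{kl}=\int_X\sigma_k\wedge\sigma_l\wedge\kappa^{n-2}$ are positive for $k\neq l$, and zero for $k=l$. Choose $i\neq j$ for which $d_{ij}\lambda_i\lambda_j$ is maximal. The formula
\[
\|\xi\|^2=\frac{\sqrt{-1}}2\int_X\xi\wedge\overline\xi\wedge\sigma_i\wedge\kappa^{n-2}
\]
defines a seminorm on the holomorphic one-forms of $X$, and $\|f_k^*\eta_k\|^2=d_{ik}\lambda_kQ_k(\alpha)$. The triangle inequality gives
\[
\sqrt{d_{ij}\lambda_jQ_j(\alpha)}\leq\sum_{k\neq i,j}\sqrt{d_{ik}\lambda_kQ_k(\alpha)}.
\]
By the choice of $i$ and $j$ we have $d_{ik}\lambda_k\leq d_{ij}\lambda_j$. Hence $\sqrt{Q_j(\alpha)}\leq\sum_{k\neq i,j}\sqrt{Q_k(\alpha)}$, and the Cauchy--Schwarz inequality completes the proof.
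\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSharp}]
A member of $\mathcal K(r,m)$ surjects onto every product of $r-1$ factors. So it is VSP, with $R_I=0$ for all proper subsets $I$ and $\dim R=2m$. Thus (1) follows from Theorem \ref{thmMain}, and (3) from Lemma \ref{lemJets}.

We next construct members of the class. Let $b_1,\dots,b_r$ be positive definite integral symmetric forms on $\ZZ^m$. Define alternating forms on $\Hom(\ZZ^{2m},\ZZ)=\ZZ^m\oplus\ZZ^m$ by
\[
\omega_k\big((x,y),(x',y')\big)=b_k(x,y')-b_k(y,x').
\]
Each $\omega_k$ is an element of $H_2(\ZZ^{2m};\ZZ)$, so it is represented by a connected sum of tori. After adding null-homologous handles, it is the image of the fundamental class under an epimorphism $\psi_k:\G_k\to\ZZ^{2m}$ from a surface group. The group $G=\ker(\sum\psi_k)$ satisfies the Riemann relations with $J(x,y)=(-y,x)$. So $G\in\mathcal K(r,m)$.

Now let $m\geq r-1$. Choose integral linear forms $u_1,\dots,u_r$ on $\ZZ^m$, any $r-1$ of which are linearly independent. Take $b_k=b_0+Nu_k^2$, where $b_0$ is the standard form and $N$ is a positive integer. Suppose that $G$ is virtually a K\"ahler image. Proposition \ref{propIneq} gives signs $\epsilon_k$, a complex structure $J'$, possibly different from $J$, and indices $i\neq j$. The forms $Q_k=\epsilon_k\omega_k(\cdot,J'\cdot)$ are positive definite, and
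\[
Q_j^{-1}Q_k=\epsilon_j\epsilon_k\,\omega_j^{-1}\omega_k=\epsilon_j\epsilon_k\,\big(b_j^{-1}b_k\oplus b_j^{-1}b_k\big).
\]
The eigenvalues of $Q_j^{-1}Q_k$ and of $b_j^{-1}b_k$ are positive, so all the signs are equal. The inequality of Proposition \ref{propIneq} says that the eigenvalues of $\sum_{k\neq i,j}Q_j^{-1}Q_k$ are at least $1/(r-2)$. It is therefore equivalent to $b_j\leq(r-2)\sum_{k\neq i,j}b_k$. Evaluate this at a vector $v_{ij}\in\QQ^m$ with $u_j(v_{ij})=1$ and $u_k(v_{ij})=0$ for $k\neq i,j$. We obtain
\[
N\leq(r-2)^2\,b_0(v_{ij},v_{ij}).
\]
The finitely many vectors $v_{ij}$ can be chosen independently of $N$. So for large $N$ the group $G$ is not virtually a K\"ahler image.

Finally let $r-1\leq m\leq\binom{r-1}2$. Let $C$ be the normalisation of an irreducible nodal plane curve of degree $r$ and geometric genus $m$. Write $\G=\pi_1(C)$ and $K=\ker(\G^r\to H_1(C;\ZZ))$, so that $K\in\mathcal K(r,m)$. Let $V\subset C^r$ be the closure of the set of ordered reduced line sections. It is irreducible by the uniform position theorem, and it surjects onto every pair of factors. Hence $G_V$ is a K\"ahler image, and $G_V\leq K$ by Abel's theorem. We show that $G_V=K$, by an argument familiar from Galois closures of generic projections \cite{Lie10}.

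The fundamental group of the complement of the dual curve maps to the wreath product $\G^r\rtimes\mathfrak S_r$, by following the $r$ points of a line section. Let $\Pi$ be the image. Then $\Pi$ surjects onto $\mathfrak S_r$, and $G_V=\Pi\cap\G^r$. The group $\Pi$ is generated by the images of meridians. A general tangent line is a simple tangent, so these images are conjugates of transpositions. They therefore have the form $\gamma_{(i)}\gamma_{(j)}^{-1}\cdot(i\,j)$, where $\gamma_{(i)}$ denotes $\gamma\in\G$ placed in the $i$-th factor.

Choose $r-1$ of these generators whose transpositions form a spanning tree. After conjugating by an element of $\G^r$, we may assume that they have $\gamma=1$, so that $\mathfrak S_r\leq\Pi$. Let $\mathcal G\subset\G$ be the set of elements $\gamma$ which occur in the generators. Then $\gamma_{(i)}\gamma_{(j)}^{-1}\in G_V$ for all $\gamma\in\mathcal G$ and all $i\neq j$.

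The stabiliser of the first index in $\Pi$ surjects onto the first factor $\G$. Indeed, it is the image of the fundamental group of a Zariski open subset of the variety of pairs consisting of a point of $C$ and a line through it, and this variety is a $\mathbb P^1$-bundle over $C$. It follows that $\mathcal G$ generates $\G$, so $G_V$ is subdirect. For distinct $i,j,k$ we have
\[
\big[\gamma_{(i)}\gamma_{(j)}^{-1},\,\delta_{(i)}\delta_{(k)}^{-1}\big]=[\gamma,\delta]_{(i)}.
\]
Hence $G_V$ contains $[\G,\G]^r$. Modulo this subgroup, the elements $\gamma_{(i)}\gamma_{(j)}^{-1}$ generate $K$. So $G_V=K$, which completes the proof of (2).
\end{proof}

Taking $r=s+1$ and $m=s$ in Theorem \ref{thmSharp}, we obtain for every $s\geq2$ a group of type $\FF_s$ and corank $2s$ which satisfies the Riemann relations and is not virtually K\"ahler. Thus the bound in Corollary \ref{corMain}(1) cannot be improved.

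\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Vol.~I}, Grundlehren Math. Wiss. 267, Springer, 1985.

\bibitem{BMP14} I. Biswas, M. Mj and D. Pancholi, \emph{Homotopical height}, Internat. J. Math. \textbf{25} (2014), no.~13.

\bibitem{BHMS13} M. R. Bridson, J. Howie, C. F. Miller III and H. Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. \textbf{135} (2013), 891--933.

\bibitem{Dee20} R. N. D\'eev, \emph{Haupt--Kapovich theorem revisited}, arXiv:2010.15359.

\bibitem{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DG05} T. Delzant and M. Gromov, \emph{Cuts in K\"ahler groups}, in: Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math. 248, Birkh\"auser, 2005, 31--55.

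\bibitem{DP19} T. Delzant and P. Py, \emph{Cubulable K\"ahler groups}, Geom. Topol. \textbf{23} (2019), 2125--2164.

\bibitem{DPS09} A. Dimca, \c{S}. Papadima and A. I. Suciu, \emph{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. \textbf{629} (2009), 89--105.

\bibitem{DI04} D. Dugger and D. C. Isaksen, \emph{Topological hypercovers and $\mathbb A^1$-realizations}, Math. Z. \textbf{246} (2004), 667--689.

\bibitem{Hau20} O. Haupt, \emph{Ein Satz \"uber die Abelschen Integrale 1. Gattung}, Math. Z. \textbf{6} (1920), 219--237.

\bibitem{Hor55} A. Horn, \emph{A characterization of unions of linearly independent sets}, J. London Math. Soc. \textbf{30} (1955), 494--496.

\bibitem{HLPSV} S. Hughes, C. Llosa Isenrich, P. Py, M. Stover and S. Vidussi, \emph{Profinite rigidity of K\"ahler groups: Riemann surfaces and subdirect products}, arXiv:2501.13761.

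\bibitem{Kap20} M. Kapovich, \emph{Periods of abelian differentials and dynamics}, in: Dynamics: topology and numbers, Contemp. Math. 744, Amer. Math. Soc., 2020, 297--315.

\bibitem{Koc10} D. H. Kochloukova, \emph{On subdirect products of type $\mathrm{FP}_m$ of limit groups}, J. Group Theory \textbf{13} (2010), 1--19.

\bibitem{Kuc14} B. Kuckuck, \emph{Subdirect products of groups and the $n$-$(n+1)$-$(n+2)$ conjecture}, Q. J. Math. \textbf{65} (2014), 1293--1318.

\bibitem{Lie10} C. Liedtke, \emph{Fundamental groups of Galois closures of generic projections}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2167--2188.

\bibitem{LI19} C. Llosa Isenrich, \emph{Branched covers of elliptic curves and K\"ahler groups with exotic finiteness properties}, Ann. Inst. Fourier \textbf{69} (2019), 335--363.

\bibitem{LI20} C. Llosa Isenrich, \emph{K\"ahler groups and subdirect products of surface groups}, Geom. Topol. \textbf{24} (2020), 971--1017.

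\bibitem{LI24} C. Llosa Isenrich, \emph{Complex hypersurfaces in direct products of Riemann surfaces}, Algebr. Geom. Topol. \textbf{24} (2024), 1467--1486; arXiv:1806.02357.

\bibitem{Mil68} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Stud. 61, Princeton Univ. Press, 1968.

\bibitem{PP15} J. V. Pereira and L. Pirio, \emph{An invitation to web geometry}, IMPA Monographs 2, Springer, 2015.

\bibitem{Qui73} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{Rad42} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford \textbf{13} (1942), 83--89.

\bibitem{Shi03} I. Shimada, \emph{Fundamental groups of algebraic fiber spaces}, Comment. Math. Helv. \textbf{78} (2003), 335--362.

\bibitem{Shi10} I. Shimada, \emph{Generalized Zariski--van Kampen theorem and its application to Grassmannian dual varieties}, Internat. J. Math. \textbf{21} (2010), 591--637.

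\end{thebibliography}

\end{document}
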